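# Bareket's conjecture for simply connected planar domains and nonpositively curved disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every negative Robin parameter, the Euclidean disk uniquely maximizes the first Robin eigenvalue among simply connected planar Lipschitz domains of given area. The same holds among simply connected surfaces with boundary and nonpositive curvature. The inequality comes with a remainder depending on the inradius.

## 1. Introduction

For a compact surface $\Omega$ with boundary and $\beta<0$, let
$$\lambda_\beta(\Omega)=\inf_{v\in H^1(\Omega)\setminus\{0\}}\frac{\int_\Omega|\nabla v|^2+\beta\int_{\partial\Omega}v^2}{\int_\Omega v^2}.$$
Write $D_R$ for the Euclidean disk of radius $R$, and $r_\Omega$ for the inradius of $\Omega$.

**Known results at fixed perimeter.** Antunes, Freitas and Krejčiřík [AFK] proved that the disk maximizes $\lambda_\beta$ among planar domains. Khalile and Lotoreichik [KhL] extended this to simply connected surfaces with Gauss curvature $K\le K_\circ$, where $K_\circ\ge0$, under an area restriction if $K_\circ>0$. In $\mathbb R^n$ the ball is optimal among convex sets [BFNT] and, by recent work of Zhao [Z], among all Lipschitz domains.

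**Known results at fixed area.** Bareket [Ba] conjectured in 1977 the stronger inequality $\lambda_\beta(\Omega)\le\lambda_\beta(D_R)$ for planar domains with $|\Omega|=\pi R^2$.

- Freitas and Krejčiřík [FK] proved it for small $|\beta|R$, and disproved it for annuli when $|\beta|R$ is large.
- Dai, Sun and Zhang [DSZ] gave a computer-assisted proof for $|\beta|R\le 4.1115\ldots$. This range is sharp if holes are allowed.
- It holds for domains close to the disk [FNT]. For a fixed smooth simply connected domain, it holds beyond a domain-dependent value of $|\beta|$, by strong-coupling asymptotics (see [PP]).

The conjecture was restated for simply connected domains in [AFK], and is listed as open in [Kr, §5.4] and [KrL]. We prove it, and extend it to surfaces.

**Theorem.** *Let $\Omega$ be either*

*(a) a bounded simply connected Lipschitz domain in $\mathbb R^2$, or*

*(b) a compact simply connected smooth Riemannian surface with nonempty $C^2$ boundary and $K\le0$.*

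*Let $|\Omega|=\pi R^2$. Then, for every $\beta<0$,*
$$\lambda_\beta(\Omega)\le\lambda_\beta(D_R)-c_0\,(R-r_\Omega)^2, \tag{1}$$
*where $c_0>0$ depends only on $\beta$ and $R$. Moreover, $\lambda_\beta(\Omega)=\lambda_\beta(D_R)$ only if $\Omega$ is isometric to $D_R$.*

We have $|\partial\Omega|\ge2\pi R$, and $\lambda_\beta(D_R)$ is strictly increasing in $R$. The theorem therefore strengthens the case $K_\circ=0$ of the main theorem of [KhL], strictly unless $\Omega$ is a Euclidean disk. We make no claim for $K_\circ>0$. For $|\beta|R>4.1115\ldots$ the result appears to be new even for convex planar domains.

The equality statement follows from (1). Indeed, suppose $r_\Omega=R$. Since $\Omega$ is simply connected and $K\le0$, the exponential map at an incenter embeds the open ball of radius $R$. The image has area at least $\pi R^2$, with equality only if it is flat. Hence it is flat and fills $\Omega$.

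**Method.** The method of parallel coordinates [PW, H, FK] uses trial functions that are constant on the boundary. These cannot give (1) for large $|\beta|$. We let the boundary values grow with the intrinsic distance from a center, and estimate the energy by comparing two families of level sets through Gauss–Bonnet. The center has the four-point alternation property of Bonnesen's minimal annulus [Bo]. All numerical checks below are explicit evaluations that can be done by hand.

## 2. Polyhedral disks

By scaling we take $R=1$. Let $\sigma=I_1/I_0$ be the ratio of modified Bessel functions, and define $k>0$ by $k\sigma(k)=-\beta$. Then $\lambda_\beta(D_1)=-k^2$. Put
$$Q[v]=\int_\Omega(|\nabla v|^2+k^2v^2)+\beta\int_{\partial\Omega}v^2 .$$
A *polyhedral disk* is a closed topological disk glued from finitely many Euclidean triangles, with angle sum at least $2\pi$ at every interior vertex.

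**Proposition.** *There is $c_1=c_1(k)>0$ such that every polyhedral disk of area $\pi$ carries a Lipschitz function $v$ with $0<v\le1$ and $Q[v]\le-c_1(1-r_\Omega)^2$.*

### The Proposition implies (1)

For polyhedral disks it gives (1) with $c_0=c_1/\pi$.

In case (b), first replace $\Omega$ by a smooth subdomain of its interior, using a diffeomorphism $C^1$-close to the identity. Fix a smooth triangulation and divide each reference triangle into $n^2$ congruent triangles. Give each small triangle the Euclidean metric whose side lengths are the Riemannian distances between its vertices. These metrics converge uniformly to the given one.

For large $n$, the angles between consecutive geodesics from an interior vertex to its neighbors sum to $2\pi$. The Euclidean comparison angles are no smaller, because $K\le0$. Thus $\Omega$ is bi-Lipschitz equivalent to polyhedral disks of area $\pi$, with constants tending to $1$. The eigenvalues and inradii converge, and (1) follows.

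In case (a), exhaust $\Omega$ by smooth Jordan domains $\Omega_n$ as in [V, Theorem 1.12]. In a fixed finite set of charts, their boundaries are uniformly Lipschitz graphs. These converge uniformly to the graphs describing $\partial\Omega$, and their derivatives converge almost everywhere.

Let $\beta_n\to\beta$. By the uniform trace and extension inequalities, normalized ground states for $(\Omega_n,\beta_n)$ extend to a bounded sequence in $H^1(\mathbb R^2)$. Along a weakly convergent subsequence, the $L^2$ norms converge and the Dirichlet integrals are lower semicontinuous. The boundary integrals also converge: the trace on $\partial\Omega$ is compact, and traces on graphs at distance $\varepsilon$ differ by $O(\sqrt\varepsilon)$ in $L^2$. Hence $\lambda_\beta(\Omega)\le\liminf\lambda_{\beta_n}(\Omega_n)$. Dilating $\Omega_n$ to area $\pi$ and applying case (b) proves (1).

### Distance from a point

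From now on $\Omega$ is a polyhedral disk of area $\pi$ and perimeter $P$. Its intrinsic metric $d$ is CAT(0) [BH, Chapter II.5]. Geodesics are therefore unique and depend continuously on their endpoints, and balls are contractible. Geodesics bend only at vertices and can be prolonged until they reach $\partial\Omega$. A geodesic meets each triangle in a connected set, so $d$ is semialgebraic on each product of two triangles.

Fix an interior point $o$ and put
$$\ell=d(o,\cdot),\qquad a=\min_{\partial\Omega}\ell,\qquad b=\max_{\partial\Omega}\ell=\max_\Omega\ell,\qquad w=b-a .$$
Away from $o$ and the vertices, $\ell$ is $C^1$ and $|\nabla\ell|=1$. Off finitely many segments it has the local form $\ell(y)+|x-y|$, where $y$ is $o$ or the last vertex on the geodesic to $x$. Consequently $\Delta\ell$ is integrable and
$$\Delta\ell\ge1/\ell. \tag{2}$$

On $\partial\Omega$, the function $\ell$ takes each value finitely often. Geodesics reach the boundary from inside, so almost everywhere on $\partial\Omega$ the outer normal and tangential derivatives satisfy
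$$\partial_\nu\ell=\cos\alpha,\qquad|\partial_s\ell|=\sin\alpha,\qquad0\le\alpha\le\pi/2 .$$

Let $\Theta(r)=\int_{\{\ell=r\}}\Delta\ell$ be the total curvature of the level curve. By Gauss–Bonnet,
$$\Theta\text{ is nondecreasing and at least }2\pi\text{ on }(0,a). \tag{3}$$
In particular $|\{\ell<a\}|\ge\pi a^2$. This also holds when $o$ is an incenter, so $a\le r_\Omega\le1$.

**Lemma 1.** *The point $o$ can be chosen so that, for all Borel functions $\Gamma\ge0$,*
$$\int_{\partial\Omega}\Gamma(\ell)\sin\alpha\ge4\int_a^b\Gamma(r)\,dr. \tag{4}$$
*For this choice,*
$$P-2\pi\ge\pi\,\frac{(1-a)^2+(b-1)^2}{a+b}\ge\max\Big\{\frac{\pi w^2}{2(a+b)},\,(1-a)^2\Big\}. \tag{5}$$

*Proof.* For $x\in\Omega$, let $\operatorname{Near}(x)$ and $\operatorname{Far}(x)$ be the sets of nearest and farthest boundary points. They are disjoint, compact, and upper semicontinuous in $x$.

Suppose that, for every $x$, the set $\operatorname{Near}(x)$ lies in a single component $A(x)$ of $\partial\Omega\setminus\operatorname{Far}(x)$. By semicontinuity, every compact subarc of $A(x)$ lies in $A(x')$ for $x'$ near $x$. Take locally constant selections from $A(x)$ and average them with a partition of unity, using arclength along $A(x)$. This gives a continuous map $n:\Omega\to\partial\Omega$ with $n(x)\in A(x)$.

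For $x\in\partial\Omega$ we have $x\in A(x)$. Sliding along $A(x)$ shows that $n|_{\partial\Omega}$ is homotopic to the identity, which is impossible for a disk.

So for some $o$, necessarily interior, two nearest and two farthest points alternate along $\partial\Omega$. Every value in $(a,b)$ is then taken at least four times, which gives (4).

By (2), (3) and the divergence theorem,
$$\int_{\partial\Omega}\ell\cos\alpha\ge2\pi,\qquad\int_{\partial\Omega}\ell^{-1}\cos\alpha\ge2\pi.$$
Put $h(r)=\frac{r^2+ab}{(a+b)r}$, so that $0<h\le1$ on $[a,b]$. Integrate $1\ge h\cos\alpha+\sqrt{1-h^2}\sin\alpha$ over $\partial\Omega$ and use (4):
$$P\ge2\pi\frac{1+ab}{a+b}+4\int_a^b\frac{\sqrt{(r^2-a^2)(b^2-r^2)}}{(a+b)r}\,dr=\frac{2\pi(1+ab)+\pi w^2}{a+b}.$$
This is the first inequality of (5). The second is elementary; for the bound $(1-a)^2$, treat $b\le2$ and $b\ge2$ separately. ∎

## 3. The trial functions

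In this section $o$ is any interior point. Let $f:[0,b]\to\mathbb R$ be continuous and piecewise $C^1$, with $0\le f'\le1$. Define
$$F=f\circ\ell,\qquad\rho(x)=\max_{y\in\partial\Omega}\big(F(y)-d(x,y)\big).$$
Both functions are $1$-Lipschitz. We have $\rho\le F$ in $\Omega$ and $\rho=F$ on $\partial\Omega$. Define $p\in[0,\alpha]$ on $\partial\Omega$ by $\sin p=f'(\ell)\sin\alpha$.

**Lemma 2.** *If $E\in C^1(\mathbb R)$ is nonnegative on $[\min\rho,\max\rho]$, then*
$$\int_\Omega E'(\rho)\le\int_{\partial\Omega}E(F)\big[\cos p-(\alpha-p)\sin p\big]-\int_\Omega E(F)f'(\ell)\,\Delta\ell. \tag{6}$$

*Proof.* By adding a small constant to $E$ and using dominated convergence, we may assume that $f$ is piecewise affine with slopes in $(0,1]$.

*Structure of $\rho$.* The function $\rho$ is now Lipschitz and semialgebraic on each triangle. By semialgebraic stratification [BCR], there is a finite graph of smooth arcs, containing the edges of the triangulation, with these properties:

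- $\rho$ is smooth off the graph;
- $\nabla\rho$ has continuous one-sided limits along each open arc;
- along each open arc, $\rho$ is either constant or has nonzero derivative.

Along the geodesic from $x$ to a maximizing point $y$, the function $\rho$ increases at unit rate. So $|\nabla\rho|=1$ off the graph, and there $\Delta\rho$ is the curvature of the level curves. These curves form a semialgebraic family, so their total absolute curvatures are uniformly bounded. By the coarea formula, this part of $\Delta\rho$ is integrable.

On $\partial\Omega$ we have $|\partial_s\rho|=\sin p$ and $\partial_\nu\rho\ge\partial_\nu F\ge0$. Hence $\partial_\nu\rho=\cos p$.

Near an interior point that is not a vertex, the functions $d(\cdot,y)$ with $y\in\partial\Omega$ are uniformly $C^{1,1}$. So $\rho$ is semiconvex there. Along an interior arc of the graph, the two limits of $\nabla\rho$ are therefore either equal, or mirror images pointing away from the arc. Let $\gamma\in[0,\pi]$ be the angle between them.

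The measure $\Delta\rho$ has density $2\sin(\gamma/2)$ on this arc, and $\rho$ varies along it at rate $\cos(\gamma/2)$. Where $\gamma<\pi$, the sublevel sets have corners with exterior angle $\gamma$, and $\gamma\le2\tan(\gamma/2)$.

For all but finitely many $t$, the set $V_t=\{\rho\le t\}$ is a surface with corners. Let $T(t)$ be the total curvature of $\{\rho=t\}$, including its corners in the interior of $\Omega$. The divergence theorem for $E(\rho)\nabla\rho$ and the coarea formula give
$$\int_\Omega E'(\rho)\le\int_{\partial\Omega}E(F)\cos p-\int E(t)T(t)\,dt. \tag{7}$$

*Comparison of level sets.* Every point with $\rho>t$ is joined to $\partial\Omega$ within $\{\rho>t\}$, by a maximizing geodesic. Hence all components of $V_t$ are disks. For $t<f(0)$ they do not meet $\partial\Omega$, and Gauss–Bonnet gives $T(t)\ge0$.

For $t=f(r)$, compare $V_t$ with the ball $U_t=\{\ell\le r\}\subset V_t$. The two sets have the same intersection with $\partial\Omega$, and $\chi(V_t)\ge1=\chi(U_t)$. At a boundary point with $F=t$, their exterior angles are $p$ and $\alpha$ respectively. The curvature of the interior vertices in $V_t\setminus U_t$ is nonpositive. Subtracting the two Gauss–Bonnet formulas gives, for almost every $r$,
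$$T(t)\ge\Theta(r)+\sum_{\partial\Omega\cap\{F=t\}}(\alpha-p).$$
Insert this into (7). Since $dt=f'(r)\,dr$ and $|\partial_sF|=\sin p$, we obtain (6). ∎

Now suppose that $\phi\in C^1(\mathbb R)$ is positive and nondecreasing, and that $W\in C^2(\mathbb R)$ and a constant $m$ satisfy
$$\phi'^2+k^2\phi^2=m+W'',\qquad W'\ge0 .$$
Put
$$v=\phi\circ\rho,\qquad B=W'+\beta\phi^2,\qquad\Psi=W\circ f,\qquad j=\tfrac12(1-f')\Psi' .$$
In integrals over $\Omega$ or $\partial\Omega$, functions of $r$ are evaluated at $r=\ell$. We claim that
$$Q[v]\le m\pi+\int_{\partial\Omega}\big[B(f)-\Psi'(1-\cos\alpha)-j\sin^2\alpha\big]-\int_\Omega\Psi'\,\Delta\ell. \tag{8}$$

To see this, let $\Phi(u)=\int_0^u\arcsin\tau\,d\tau$. Its power series shows that $\Phi(u)\ge u^2/2$ and $\Phi(\varepsilon u)\le\varepsilon^2\Phi(u)$ for $u,\varepsilon\in[0,1]$. The bracket in (6) equals
$$1+\Phi(f'\sin\alpha)-f'\big(1-\cos\alpha+\Phi(\sin\alpha)\big),$$
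which is at most $1-f'(1-\cos\alpha)-\frac12f'(1-f')\sin^2\alpha$. Taking $E=W'$ proves (8).

## 4. Estimates for Bessel functions

Define
$$N(t)=t(1-\sigma^2),\qquad M(t)=t(N-\sigma),\qquad Z(t)=I_0^2M-t^2/2 .$$
The equation $\sigma'=1-\sigma^2-\sigma/t$ gives
$$\sigma'=\frac M{t^2},\qquad N'=1+\sigma^2-2\sigma N,\qquad M'=tN'=N-2\sigma M,\qquad N''=-\frac{2M^2}{t^3}-2\sigma N'. \tag{9}$$
Hence $Z'=I_0^2N-t$ and $Z''=I_0^2+I_1^2-1$. So $Z=t^4/16+\cdots$ has nonnegative Taylor coefficients. In particular $\sigma'>0$, and
$$tZ'(t)\ge4Z(t),\qquad Z(\varepsilon t)\le\varepsilon^4Z(t)\quad(0\le\varepsilon\le1). \tag{10}$$

**Lemma 3.**

1. *For $0<t\le9/4$ we have $Z(t)<t^2/2$.*
2. *For $t\ge9/4$ we have $\sigma>0.73$, $\ t\sigma\ge1.65$ and $-N'\le1/32$.*
3. *For $k\ge9/4$ and $0\le t\le k$, the function $\mathcal D(t)=kN(t)-k\sigma(k)-M(t)$ satisfies*
$$I_0(t)^2\,\mathcal D(t)\le\tfrac1{16}\big(\sqrt{Z(k)}-\sqrt{Z(t)}\big)^2 .$$

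*Proof.* The power series give $I_0(9/4)=2.7270\ldots$ and $I_1(9/4)=2.0039\ldots$. So at $t=9/4$,
$$0.7348<\sigma<0.7349,\qquad N>1.03,\qquad N'>0.01,\qquad Z/t^2<0.494.$$
Since $Z/t^2$ and $\sigma$ increase, part 1 and the first two claims of part 2 follow.

By (9), $I_0^2N'$ is decreasing. So there is $t_1\in(9/4,\infty]$ such that $N'>0$ before $t_1$ and $N'<0$ after it. Between $9/4$ and $t_1$, the inequality $0\le M'=M/t+\sigma-2\sigma M$ gives
$$M\le\big(2-1/(t\sigma)\big)^{-1}<0.72.$$
After $t_1$, $M$ decreases. Thus $M<0.72$ on $[9/4,\infty)$. Also $N\ge1$ on this interval, because $N'=(1-\sigma)^2>0$ wherever $N=1$.

For $t>t_1$,
$$(-t^3N')'=2M^2+(2t\sigma-3)t^2N'\le1.04 .$$
Therefore $-N'\le1.04\,(t-\frac94)/t^3\le1.04\cdot\frac{64}{2187}<\frac1{32}$. This completes part 2.

For $t\ge9/4$ put $u=t/I_0^2\le1$. Then
$$Z'\ge I_0^2(1-u),\qquad Z\le I_0^2(\tfrac34-u)\le I_0^2(1-u)^2,$$
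so $(\sqrt Z)'\ge I_0/2$ there.

Finally, $\mathcal D(k)=0$ and $\mathcal D'=(k-t)N'$. With $t_*=\max\{t,9/4\}$, this gives $\mathcal D(t)\le(k-t_*)^2/64$. Hence
$$I_0(t)^2\mathcal D(t)\le\frac1{64}\Big(\int_{t_*}^kI_0\Big)^2,$$
and part 3 follows. ∎

By the *Bessel profile* we mean the choice
$$\phi(t)=I_0(kt_+),\qquad W(t)=Z(kt_+),\qquad m=k^2.$$
For this profile and $0\le t\le1$,
$$B(t)=W(t)+I_0(kt)^2\,\mathcal D(kt)-\tfrac m2\big(1-(1-t)^2\big). \tag{11}$$

## 5. Proof of the Proposition

Choose $o$ as in Lemma 1. Since $a\le r_\Omega\le1$, it suffices to find a positive Lipschitz function $v$, bounded above in terms of $k$ alone, with $Q[v]\le-c(k)(1-a)^2$ for some $c(k)>0$. We distinguish four cases, which together are exhaustive.

### Case 1: $k\le9/4$

This is the parallel-coordinate argument of [FK]. Use the Bessel profile, and apply Lemma 2 with an incenter as base point and with
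$$f(r)=1-(r_\Omega-r)_+,\qquad t_0=1-r_\Omega,\qquad E=W'-W'(t_0).$$
Then $\rho=1-d(\cdot,\partial\Omega)\ge t_0\ge0$ and $p=0$. By (3) and $P\ge2\pi$,
$$\int_\Omega W''(\rho)\le\int_{t_0}^1W''(t)\big[P-2\pi(1-t)\big]dt\le PW'(1)-2\pi W(1).$$
By (11), $Q[v]\le(Z(k)-k^2/2)(P-2\pi)$. Lemma 3(1) and (5) finish this case.

### Case 2: $b\le1$

Take $v=I_0(k\ell)$. By (2), $\Delta v\ge k^2v$. Hence
$$Q[v]\le k\int_{\partial\Omega}v^2\big(\sigma(k\ell)-\sigma(k)\big)\le-c(k)\int_{\partial\Omega}(1-\ell).$$
By (4), the last integral is at least $(1-b)P+2w^2\ge(1-a)^2$.

### Case 3: $k\ge9/4$ and $w\ge3/2$

Write $\sigma=\sigma(k)$ and take
$$\phi(t)=e^{k\sigma t},\qquad W=\frac{1+\sigma^2}{4\sigma^2}\,\phi^2,\qquad m=0.$$
By (9) and Lemma 3(2),
$$W'=2k\sigma W\ge3.3\,W,\qquad B=\Big(1-\frac{N'(k)}{1+\sigma^2}\Big)W\le1.025\,W .$$
Put $g=r-b+\frac{11}6$ and define $f=W^{-1}\circ\Psi$, where
$$\Psi=\begin{cases}g^2+\frac19,&g\ge\frac13,\\[2pt] \frac29e^{3g-1},&g\le\frac13.\end{cases}$$
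Then $\Psi\in C^{1,1}$, $\Psi''\le2$ and $0<\Psi'\le3\Psi$. So $0<f'\le\Psi'/(3.3\Psi)<1$. The maximum of $v$ depends only on $k$.

Integrating the last term of (8) by parts gives
$$Q[v]\le2\pi-\int_{\partial\Omega}(q+j\sin^2\alpha),\qquad q=\Psi'-1.025\,\Psi .$$
Both $q$ and $j$ are positive on $[0,b]$.

The range $\frac13\le g\le\frac{11}6$ corresponds to a subinterval of $[a,b]$, since $w\ge3/2$. On this range
$$q=2g-1.025\big(g^2+\tfrac19\big),\qquad j\ge g-\frac{20}{33}\,\frac{g^2}{g^2+1/9}\ge j_0:=\tfrac89\big(g-\tfrac12\big).$$
For the last inequality, bound the concave function $g^2/(g^2+1/9)$ by its tangent $0.72+0.18g$ at $g=1$.

Let $\Gamma(g)=\min_{0<u\le1}(q/u+j_0u)$, so that $q+j\sin^2\alpha\ge\Gamma\sin\alpha$. Explicitly, $\Gamma=q+j_0$ if $j_0\le q$, and $\Gamma=2\sqrt{qj_0}$ otherwise. As a minimum of concave functions, $\Gamma$ is concave. Direct evaluation gives:

| $g$ | $1/3$ | $7/12$ | $5/6$ | $13/12$ | $4/3$ | $19/12$ | $11/6$ |
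|---|---|---|---|---|---|---|---|
| $\Gamma\ge$ | 0.29 | 0.77 | 1.13 | 1.36 | 1.47 | 1.36 | 0.71 |

By concavity, $\Gamma>0$ and the trapezoid rule underestimates its integral. So $4\int\Gamma\,dg\ge6.59$. By (4), $Q[v]\le2\pi-6.59<-0.3$.

### Case 4: $k\ge9/4$, $a\le1\le b$ and $w\le3/2$

Put
$$c=\min\{\tfrac12,\,2-b\},\qquad g(r)=r+c,\qquad g_a=g(a)\ge\tfrac12,\qquad G=g(b)\le2 .$$
We speak of *type I* if $b\le3/2$, so that $c=1/2$. We speak of *type II* if $b>3/2$, so that $G=2$.

Use the Bessel profile, with $\phi^2$, $W$ and $m$ multiplied by $G^2/Z(k)$, so that $W(1)=G^2$. Define $f$ by
$$W(f)=g^2\ \text{ on }[a,b],\qquad f'=1\ \text{ on }(0,a).$$
Then $f\le f(b)=1$, so $v$ is bounded in terms of $k$. From (10) we obtain
$$\sqrt{g/G}\le f\le1,\qquad 0<f'\le\frac1{2g}\le1,\qquad j\ge g-\tfrac12\qquad\text{on }[a,b], \tag{12}$$
$$\Psi(a-u)\le g_a^2(1-u)^4\qquad(0\le u\le a). \tag{13}$$
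By (11) and Lemma 3(3), on $[a,b]$ we have
$$B(f)\le g^2+\tfrac1{16}(b-r)^2-\tfrac m2\big(1-(1-f)^2\big). \tag{14}$$

**Step 1: the terms containing $m$.** We show that
$$\int_{\partial\Omega}\big(1-(1-f)^2\big)\ge2\pi. \tag{15}$$
Put $Y=G+\sqrt{Gg_a}>w$ and $s=a+b$. By (12), $1-f\le(b-r)/Y$. Applying (4) to $w^2-(b-r)^2$ shows that the left side of (15) is at least
$$\Big(1-\frac{w^2}{Y^2}\Big)P+\frac{8w^3}{3Y^2}.$$
By (5), $P\ge2\pi(1+w^2/(4s))$. Since $4/(3\pi)>0.4$, it suffices to check that
$$Y^2-w^2-4s(1-0.4w)\ge0.$$

- In type I, $Y\ge G+g_a=s+1$. The expression is at least $(s-1)^2+w(1.6s-w)\ge0$.
- In type II, $Y\ge3$ and $s\le2+w$. The expression is at least $1-0.8w+0.6w^2>0$.

This proves (15). So the last term of (14) absorbs the term $m\pi$ in (8).

**Step 2: an auxiliary vector field.** Put
$$\mu=\frac{17}{16},\qquad\omega=\frac{\mu ab+c(2-c)-b^2/16}{a+b},\qquad\kappa=\mu+\omega .$$
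On $[a,b]$ define
$$q=(r-a)(b-r)\Big(\mu+\frac\omega r\Big),\qquad H=g^2+\tfrac1{16}(b-r)^2+q .$$
The constants $\mu$ and $\omega$ are chosen so that the cubic and linear terms of $rH-g^2$ vanish. Thus, for some constant $C$,
$$rH=g^2+\Lambda r^2+C,\qquad\Lambda=2c-1+\mu a+\tfrac{15}{16}b-\omega. \tag{16}$$

In type I, $16(a+b)\omega=17ab+12-b^2$. This is positive, and it is at most $15(a+b)$: the difference $17ab+12-b^2-15(a+b)$ increases with $a$ and is negative at $a=1$. So $0<\omega\le\frac{15}{16}$ and $\Lambda\ge a$.

In type II, $w\ge\frac12$ and
$$0<\omega=\frac{(2-\mu w)\,b}{2b-w}\le\frac{3(2-w)}{2(3-w)}\le\frac9{10}.$$
Since also $\omega\le2-\mu w$, we get $\Lambda=3-\mu w-\omega\ge1$.

In both types, therefore,
$$\mu\le\kappa\le2,\qquad\Lambda\ge a,\qquad q\ge0.$$

Moreover, $H\le2g=\Psi'$ on $[a,b]$. Indeed, by (16) the function $r(2g-H)$ is affine in $r^2$, so it suffices to check the endpoints. There the inequality reads $G^2\le2G$ and $w^2/16\le g_a(2-g_a)$. Both hold, because $G\le2$, $g_a\ge\frac12$ and $2-g_a\ge w$.

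Extend $H$ to $[0,a]$ by $H(r)=H(a)-2\Lambda(a-r)$. Combining (8), (12), (14), (15) and $H\le\Psi'$ on $[a,b]$, we get
$$Q[v]\le\int_{\partial\Omega}H\cos\alpha-\int_\Omega\Psi'\Delta\ell-\int_{\partial\Omega}\big[q+(g-\tfrac12)\sin^2\alpha\big].$$
Apply the divergence theorem to $H\nabla\ell$ in the first integral. Apply the AM–GM inequality and (4) in the last. This gives
$$Q[v]\le\int_\Omega\big[H'-(\Psi'-H)\Delta\ell\big]-8J,\qquad J=\int_a^b\sqrt{q\,(g-\tfrac12)}\,dr. \tag{17}$$

**Step 3: the area integral.** On $\{\ell>a\}$, (2) and (16) bound the integrand in (17) by $((rH)'-\Psi')/r=2\Lambda$. On $\{\ell<a\}$ we have $H'=2\Lambda$. Since $|\Omega|=\pi$, the integral is at most
$$2\pi\Lambda-\int_0^a(\Psi'-H)\,\Theta\,dr.$$

For $0\le u\le a$ let
$$X(u)=\int_{a-u}^a(\Psi'-H)\,dr=g_a^2-\Psi(a-u)-uH(a)+\Lambda u^2 .$$
We have $H(a)\le g_a^2+\frac9{64}$, $\ g_a^2\ge\frac14$, $\ \Lambda\ge u$ and $1-u-(1-u)^4\ge3u(1-u)^2$. Together with (13), these give
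$$X(u)\ge u\big[\tfrac34(1-u)^2+u^2-\tfrac9{64}\big]\ge0 .$$
By (3) and integration by parts, $\int_0^a(\Psi'-H)\Theta\,dr\ge2\pi X(a)$. So the integral in (17) is at most
$$2\pi\big(\Lambda-X(a)\big)=2\pi\big(\Lambda+C+\Psi(0)\big).$$

Evaluating (16) at $r=1$ gives
$$\Lambda+C=\kappa(1-a)(b-1)+\tfrac1{16}(b-1)^2.$$
Also $g_a(1-a)\le(a+\frac12)(1-a)\le\frac9{16}$, so (13) gives $\Psi(0)\le\frac{81}{256}(1-a)^2$. With $\theta=(1-a)/w\in[0,1]$, we conclude that
$$Q[v]\le2\pi w^2\,\Pi(\kappa,\theta)-8J,\qquad\Pi=\kappa\theta(1-\theta)+\tfrac{81}{256}\theta^2+\tfrac1{16}(1-\theta)^2. \tag{18}$$

**Step 4: a lower bound for $J$.** For every affine function $L\ge0$ on $[a,b]$,
$$\int_a^b\sqrt{(r-a)(b-r)L(r)}\,dr\ge\tfrac4{15}w^2\sqrt{L(a)+L(b)}. \tag{19}$$
Indeed, the left side is concave in $L$, and equality holds when $L$ vanishes at an endpoint. We use (19) to obtain bounds of the form $J\ge\frac4{15}w^2\sqrt S$.

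*Type I.* Here $g-\frac12=r$. Taking $L=\mu r+\omega$ gives
$$S=2\kappa-\mu w(2\theta-1).$$
Since $w\theta\le1$, we have $S\ge2\kappa-\frac{17}{24}$ for $\theta\le\frac34$, and $S\ge2\kappa-\frac{17}{16}$ for all $\theta$. If $\theta\ge\frac34$, then $b\le\frac43$. In that case $\omega\ge\frac3{4b}-\frac b{16}>\frac7{16}$, so $\kappa\ge\frac32$.

*Type II.* Take $L=g-\frac12$, so that $L(a)+L(b)=3-w$. The ratio $L(r)/(r-a)$ is nonincreasing. Hence the barycenter of the measure $\sqrt{(r-a)(b-r)L}\,dr$ is at most that of $(r-a)\sqrt{b-r}\,dr$, which is
$$\bar r=a+\tfrac47w=1+(\tfrac47-\theta)w.$$
The function $\sqrt{\mu+\omega/r}$ is convex and decreasing. By Jensen's inequality and (19), we may take
$$S=(3-w)(\mu+\omega/\bar r).$$
Here $\bar r\le\frac54$ for $\theta\ge\frac37$, and $\bar r\le2$ for all $\theta$. Moreover $3-w\ge\hat\kappa:=\max\{\frac32,\kappa\}$. To check $3-w\ge\kappa$, use $\kappa\le2$ if $w\le1$, and $\kappa\le\mu+2-\mu w$ if $w\ge1$.

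**Step 5: conclusion.** By (18),
$$Q[v]\le-2\pi w^2\Big(\frac{16}{15\pi}\sqrt S-\Pi\Big).$$
Each entry of the following table gives a lower bound for $\frac{16}{15\pi}\sqrt S$, followed by an upper bound for the quadratic $\Pi(\kappa,\cdot)$ on the stated range of $\theta$. Recall that $\omega=\kappa-\mu$.

| Range | $S\ge$ | $\kappa=17/16$ | $\kappa=3/2$ | $\kappa=2$ |
|---|---|---|---|---|
| I, $\theta\le3/4$ | $2\kappa-17/24$ | 0.404; 0.384 | 0.513; 0.485 | 0.615; 0.605 |
| I, $\theta\ge3/4$ | $2\kappa-17/16$ | not needed | 0.472; 0.464 | 0.581; 0.557 |
| II, $\theta\ge3/7$ | $\hat\kappa(\mu+4\omega/5)$ | 0.428; 0.384 | 0.494; 0.485 | 0.646; 0.605 |
| II, $\theta\le3/7$ | $\hat\kappa(\mu+\omega/2)$ | 0.428; 0.339 | 0.470; 0.446 | 0.594; 0.569 |

Rows 1 and 3 use the unrestricted maximum
$$\max_\theta\Pi=\frac{\kappa^2-81/1024}{4(\kappa-97/256)}.$$
In rows 2 and 4 the maximum is attained at $\theta=3/4$ and $\theta=3/7$ respectively.

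On each of the intervals $[\frac{17}{16},\frac32]$ and $[\frac32,2]$, the square root of the listed bound for $S$ is concave in $\kappa$. The maximum of $\Pi$ over $\theta$ is convex in $\kappa$. So the table shows that $\frac{16}{15\pi}\sqrt S-\Pi\ge0.008$ for all admissible parameters. Therefore
$$Q[v]\le-\frac{w^2}{20}\le-\frac{(1-a)^2}{20}.$$
This completes Case 4, and proves the Proposition and the Theorem. ∎

## 6. The Dirichlet-to-Neumann operator

The lowest eigenvalue of the Dirichlet-to-Neumann operator of $-\Delta+k^2$ is the infimum in the following corollary. Khalile and Lotoreichik bounded it at fixed perimeter. We obtain the bound at fixed area.

**Corollary.** *For $\Omega$ as in the Theorem and every $k>0$,*
$$\inf_{v\in H^1(\Omega)\setminus H^1_0(\Omega)}\frac{\int_\Omega(|\nabla v|^2+k^2v^2)}{\int_{\partial\Omega}v^2}\le k\,\frac{I_1(kR)}{I_0(kR)},$$
*with equality only if $\Omega$ is isometric to $D_R$.*

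*Proof.* Take $\beta=-k\sigma(kR)$, so that $\lambda_\beta(D_R)=-k^2$. Insert the Robin ground state of $\Omega$ into the quotient and apply the Theorem. ∎

## References

[AFK] P. R. S. Antunes, P. Freitas, D. Krejčiřík, *Bounds and extremal domains for Robin eigenvalues with negative boundary parameter*, Adv. Calc. Var. 10 (2017), 357–379.

[Ba] M. Bareket, *On an isoperimetric inequality for the first eigenvalue of a boundary value problem*, SIAM J. Math. Anal. 8 (1977), 280–287.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[Bo] T. Bonnesen, *Über das isoperimetrische Defizit ebener Figuren*, Math. Ann. 91 (1924), 252–268.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BFNT] D. Bucur, V. Ferone, C. Nitsch, C. Trombetti, *A sharp estimate for the first Robin–Laplacian eigenvalue with negative boundary parameter*, Rend. Lincei Mat. Appl. 30 (2019), 665–676.

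[DSZ] G. Dai, Y. Sun, Y. Zhang, *The sharp planar threshold in Bareket's conjecture*, arXiv:2612.09325.

[FNT] V. Ferone, C. Nitsch, C. Trombetti, *On a conjectured reverse Faber–Krahn inequality for a Steklov-type Laplacian eigenvalue*, Commun. Pure Appl. Anal. 14 (2015), 63–82.

[FK] P. Freitas, D. Krejčiřík, *The first Robin eigenvalue with negative boundary parameter*, Adv. Math. 280 (2015), 322–339.

[H] P. Hartman, *Geodesic parallel coordinates in the large*, Amer. J. Math. 86 (1964), 705–727.

[KhL] M. Khalile, V. Lotoreichik, *Spectral isoperimetric inequalities for Robin Laplacians on 2-manifolds and unbounded cones*, J. Spectr. Theory 12 (2022); arXiv:1909.10842.

[Kr] D. Krejčiřík, *Spectral geometry: old questions and new answers*, arXiv:2609.28602.

[KrL] D. Krejčiřík, V. Lotoreichik, *Optimization of the second Robin eigenvalue on a planar exterior domain under fixed area constraint*, arXiv:2610.34320.

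[PP] K. Pankrashkin, N. Popoff, *Mean curvature bounds and eigenvalues of Robin Laplacians*, Calc. Var. Partial Differential Equations 54 (2015), 1947–1961.

[PW] L. E. Payne, H. F. Weinberger, *Some isoperimetric inequalities for membrane frequencies and torsional rigidity*, J. Math. Anal. Appl. 2 (1961), 210–216.

[V] G. Verchota, *Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains*, J. Funct. Anal. 59 (1984), 572–611.

[Z] L. Zhao, *An isoperimetric inequality for the first Robin eigenvalue with a negative boundary parameter*, arXiv:2612.01460.
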